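\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,allcolors=black]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title[Nilpotent-by-polycyclic groups]
{All Borel actions of finitely generated metabelian groups and finitely generated amenable linear groups are hyperfinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Borel action, free or not, of a countable nilpotent-by-(virtually polycyclic) group is hyperfinite. This answers Weiss's question for $\Z\wr\Z$, for all finitely generated metabelian groups, and for all finitely generated linear groups.
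\end{abstract}

\maketitle

\section{Introduction}
In \cite{Weiss}, Weiss asked whether the orbit equivalence relation of a Borel action of a countable amenable group must be hyperfinite. In \cite{JKL}, Jackson, Kechris and Louveau gave a positive answer for finitely generated groups of polynomial growth. Gao and Jackson \cite{GJ} did so for abelian groups, and Schneider and Seward \cite{SS} for locally nilpotent groups. In \cite{CJMST}, Conley, Jackson, Marks, Seward and Tucker-Drob used Borel asymptotic dimension to treat all actions of polycyclic groups and of locally virtually nilpotent groups. They also treated the \emph{free} actions of $\Z_2\wr\Z$ and of solvable groups of finite Pr\"ufer rank. In \cite{GMRS}, Greb\'ik, Marks, Rozho\v{n} and Shinko showed that sufficiently slow Borel dimension growth implies hyperfiniteness.

The introduction of \cite{GMRS} singles out two obstacles to further progress. One is non-freeness, which was left open in \cite{CJMST} even for $\Z_2\wr\Z$, a group with uncountably many subgroups. The other is wreath products, where the test problem is $\Z\wr\Z$, a group of infinite asymptotic dimension. Here we answer Weiss's question for a class of groups in which both obstacles occur together.

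We start from the way Wang \cite{Wang}, and independently Shinko, Weilacher and Yu \cite{SWY}, handle the non-free part of a family of commuting functions. By a Noetherian property, the relations that hold eventually at a point follow from finitely many of them, so it is enough to study a \emph{core} on which these finitely many relations hold exactly. For a group $G$ with a normal subgroup $N$, we read ``eventually'' as ``up to an element of $N$''. The stabilizers need not be finitely generated, but their images in a polycyclic quotient $G/N$ are, and this gives countably many cores. Unlike the cores in \cite{Wang}, ours may have infinite asymptotic dimension, so we need a new criterion for hyperfiniteness. Call a self-map of an extended metric space \emph{bounded} if it moves points a uniformly bounded distance.

\begin{theorem}\label{thm:criterion}
Let $\rho$ be a Borel extended metric with finite balls on a standard Borel space $Y$. Suppose there are $C\in\N$ and $k:\N\to\N$ such that for all integers $r,R\geq1$ there are bounded Borel maps $\varphi,\psi:Y\to Y$ with
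\[
\abs{\varphi(B(y,r))}\leq C
\quad\text{or}\quad
\abs{\psi(B(y,R))}\leq k(r)
\]
for each $y\in Y$. Then the finite-distance relation $E_\rho$ is hyperfinite.
\end{theorem}

If the first alternative always holds, this is the case of finite Borel asymptotic dimension. In the second alternative, the point is that the bound does not depend on $R$.

\begin{theorem}\label{thm:main}
Let $G$ be a countable group with a nilpotent normal subgroup $N$ such that $G/N$ is virtually polycyclic. Then the orbit equivalence relation of every Borel action of $G$ on a standard Borel space is hyperfinite.
\end{theorem}

We actually prove the more general Theorem~\ref{thm:upgrade}, in which nilpotency is replaced by a growth condition. It has the following consequences.

\begin{corollary}\label{cor:main}
Every Borel action of each of the following groups is hyperfinite:
\begin{enumerate}[label=(\roman*)]
\item finitely generated metabelian groups, such as $\Z\wr\Z$, $\Z_2\wr\Z^d$ and the free metabelian groups of finite rank;
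\item finitely generated amenable groups that are linear over some field;
\item wreath products $L\wr Q$, where $L$ is finitely generated and virtually nilpotent and $Q$ is virtually polycyclic.
\end{enumerate}
\end{corollary}

Every non-amenable countable group has a non-hyperfinite Borel action \cite{JKL}. So by (ii), a finitely generated linear group is amenable if and only if all its Borel actions are hyperfinite. Our cores depend on the maximal condition for subgroups of $G/N$, and we do not settle the following.

\begin{question}
Is every Borel action, with arbitrary stabilizers, of a countable solvable group hyperfinite?
\end{question}

\textbf{Sources of the methods.} The hypothesis of Theorem~\ref{thm:criterion} is a Borel relative of Dranishnikov's asymptotic property C, and more precisely of Dydak's APD profiles \cite{Dydak}. For the non-Borel property in $\bigoplus_{\N}\Z$ and $\Z\wr\Z$, see \cite{Yamauchi} and \cite{ZhuWu}. The proof of Theorem~\ref{thm:criterion} splits the space in two. On one part we use a finite index argument as in \cite{JKL,CJMST}. On the other we use a pointwise form of the orthogonal marker method of \cite{GJ}, close to \cite[Theorem 1.10]{CJMST} and \cite[Theorem C]{GMRS}. The color reduction in Sections 4 and 5 is that of Cole and Vishkin \cite{CV}; such algorithms were brought into descriptive combinatorics by Bernshteyn \cite{Bernshteyn}. Random ball carving with the Local Lemma was used for graphs of polynomial growth by Bernshteyn and Yu \cite{BY}. Running a local rule on a coloring of a group that is only seen locally also occurs in \cite{SWY,Wang}.

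Section 2 collects definitions and quoted results. Section 3 proves Theorem~\ref{thm:criterion}. Section 4 constructs partitions of the $N$-orbits whose boundary is sparse in the $G$-orbits, with no assumption on stabilizers. Section 5 introduces the cores and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\section{Preliminaries}

A countable Borel equivalence relation is \emph{hyperfinite} when it is an increasing union of a sequence of Borel equivalence relations with finite classes.

\begin{proposition}[{\cite[Proposition 1.3]{JKL}}]\label{prop:closure}
Let $E$ be a countable Borel equivalence relation on $X$.
\begin{enumerate}[label=(\roman*)]
\item If $X$ is a countable union of Borel sets on each of which $E$ is hyperfinite, then $E$ is hyperfinite.
\item If $F\subseteq E$ is hyperfinite and each $E$-class contains finitely many $F$-classes, then $E$ is hyperfinite.
\end{enumerate}
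\end{proposition}

Part (i) combines two closure properties from \cite{JKL}: passing to the saturation of a Borel set, and taking countable unions of invariant Borel sets.

We fix a Borel linear order on each standard Borel space, and ``least'' refers to this order. All choices below are made from finite sets, so they are Borel by the Lusin--Novikov theorem. By \cite{KST}, a Borel graph of degree at most $\Delta$ has a Borel proper $(\Delta+1)$-coloring and a Borel maximal independent set. We write $B(y,r)$ for a closed ball and $\norm{\varphi}=\sup_y\rho(y,\varphi(y))$. If balls are finite, then the fibers of a bounded map are finite subsets of $E_\rho$-classes.

We use the Lov\'asz Local Lemma \cite{AS} only in the following finite form. Suppose that each of finitely many events has probability at most $\varepsilon$ and is mutually independent of all but at most $\Delta$ of the events, itself included. If $3\varepsilon\Delta\leq1$, then with positive probability none of them occurs.

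Subgroups and quotients of virtually polycyclic groups are virtually polycyclic, and in particular finitely generated. We will also need the following.

\begin{theorem}[Conley, Jackson, Marks, Seward, Tucker-Drob]\label{thm:dad}
For each virtually polycyclic group $P$ there is a constant $C_P$ with the following property. Let $P$ act freely and continuously on a compact metrizable zero-dimensional space $\Omega$, and let $S\subseteq P$ be finite. Then there are a continuous map $\chi:\Omega\to\{1,\ldots,C_P\}$ and a finite set $F\subseteq P$ such that for all $\omega\in\Omega$ and $s_1,\ldots,s_m\in S$,
\[
\chi(\omega)=\chi(s_1\omega)=\cdots=\chi(s_m\cdots s_1\omega)
\quad\Longrightarrow\quad
s_m\cdots s_1\in F.
\]
\end{theorem}

This is the bound on dynamic asymptotic dimension in \cite[Theorem 1.3]{CJMST}, with the open cover shrunk to a clopen partition.

Logarithms are in base $2$. Put $\exp_0(t)=t$ and $\exp_{h+1}(t)=2^{\exp_h(t)}$. A function $\N\to\N$ is \emph{elementary} if it is bounded by some $\exp_h$. Sums, products, powers and compositions of elementary functions are elementary, while $i\mapsto\exp_i(1)$ is not.

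A \emph{length function} on a group $G$ is a map $\abs{\cdot}:G\to\N$ that vanishes exactly at $1$ and satisfies $\abs{g^{-1}}=\abs g$ and $\abs{gh}\leq\abs g+\abs h$. Given a normal subgroup $N$, we write
\[
B_n=\{g\in G:\abs g\leq n\},
\qquad
A_n=N\cap B_n.
\]
These sets are symmetric and contain $1$, and normality gives
\begin{equation}\label{eq:normal}
B_mA_n^r\subseteq A_{n+2m}^rB_m.
\end{equation}
We call $(G,N)$ \emph{moderate} if there are a length function and an elementary function $d$ such that
\begin{equation}\label{eq:moderate}
\abs{B_n}\leq d(n)
\quad\text{and}\quad
\abs{A_n^r}\leq r^{d(n)}
\qquad\text{for all }n\geq1,\ r\geq2.
\end{equation}

\begin{lemma}\label{lem:nilpotent}
If $G$ is countable and $N$ is a nilpotent normal subgroup, then $(G,N)$ is moderate.
\end{lemma}

\begin{proof}
Let $g_1,g_2,\ldots$ generate $G$, and let $\abs g$ be the least value of $i_1+\cdots+i_m$ with $g=g_{i_1}^{\pm1}\cdots g_{i_m}^{\pm1}$. Counting words gives $\abs{B_n}\leq3^n$. Let $N$ have class at most $c$, where $c\geq1$, and put $a=\abs{A_n}$.

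Each element of $A_n^r$ is the image of a positive word of length $r$ in the free nilpotent group of class $c$ on $a$ generators. The Magnus embedding \cite[Chapter 5]{MKS} maps this group injectively into the ring of integer polynomials in non-commuting variables $t_1,\ldots,t_a$ modulo terms of degree greater than $c$, and sends the generators to $1+t_1,\ldots,1+t_a$. A positive word of length $r$ goes to a polynomial with constant term $1$ and coefficients in $\{0,\ldots,r^c\}$. There are at most $ca^c$ non-constant monomials, so
\[
\abs{A_n^r}\leq(r^c+1)^{ca^c}\leq r^{(c+1)c\,3^{cn}}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:criterion}}

We first choose the scales. Let $D_{-1}=D_0=1$. For $j\geq1$, once $D_{j-1}$ is known, put
\[
k_j=k(3D_{j-2}),\qquad
b_j=1+k(3D_{j-1}),\qquad
\ell_j=10D_{j-1},\qquad
R_j=(b_j+1)\ell_j.
\]
Let $\varphi_j,\psi_j$ be the maps given by the hypothesis for $r=3D_{j-2}$ and $R=R_j$, and choose an integer
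\[
D_j\geq R_j+\norm{\varphi_j}+\norm{\psi_j}.
\]
Then $D_j\geq10D_{j-1}$, so $D_1+\cdots+D_j\leq2D_j$. Note that $b_j=1+k_{j+1}$. We use $D_{j-2}$ rather than $D_{j-1}$ for the small scale so that $k_{j+1}$ is known before $R_j$ is chosen.

Say that $j$ is \emph{thin at} $y$ if $\abs{\varphi_j(B(y,3D_{j-2}))}\leq C$. Let $Y'$ be the $E_\rho$-saturation of the set of points at which infinitely many $j$ are thin. It is a Borel set.

\begin{lemma}\label{lem:thin}
$E_\rho\upharpoonright Y'$ is hyperfinite.
\end{lemma}

\begin{proof}
For $e\in\{1,2\}$, let $Z_e$ be the set of points at which infinitely many $j\equiv e\pmod 2$ are thin. By Proposition~\ref{prop:closure}(i), it is enough to treat the saturation of $Z_e$. For $j\equiv e\pmod2$ put
\[
\Phi_j=\varphi_j\circ\varphi_{j-2}\circ\cdots\circ\varphi_e.
\]
The relations $\Phi_j(x)=\Phi_j(y)$ form an increasing sequence of finite Borel equivalence relations. Let $F\subseteq E_\rho$ be their union.

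Let $y\in Z_e$ and let $y_0,\ldots,y_C$ lie in the $E_\rho$-class of $y$. Choose $j>2$ with $j\equiv e\pmod 2$, thin at $y$, and so large that all $y_i$ lie in $B(y,D_{j-2})$. Since $\norm{\Phi_{j-2}}\leq2D_{j-2}$, the points $\Phi_{j-2}(y_i)$ lie in $B(y,3D_{j-2})$. Hence two of the points $\Phi_j(y_i)$ coincide. So the class of $y$ contains at most $C$ many $F$-classes, and Proposition~\ref{prop:closure}(ii) applies.
\end{proof}

For each $x\notin Y'$ there is $j_0(x)$ such that
\begin{equation}\label{eq:eventual}
\abs{\psi_j(B(x,R_j))}\leq k_j\qquad\text{for all }j\geq j_0(x).
\end{equation}
We now define Borel maps $p_j^n:Y\to Y$ for $1\leq j\leq n$, by recursion on $n$ and, for fixed $n$, by downward recursion on $j$. Write
\[
\pi_j^n=p_n^n\circ\cdots\circ p_j^n,\qquad \pi_{n+1}^n=\mathrm{id}.
\]
For $z\in Y$ put
\[
T_j^n(z)=\{m: j\leq m\leq n,\ \pi_{j+1}^m\text{ is not constant on }B(z,3D_j)\},
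\qquad
t_j^n(z)=\min\{b_j,\abs{T_j^n(z)}\}.
\]
These depend only on maps that are already defined. Let $p_j^n(y)$ be the least $z$ such that
\begin{equation}\label{eq:cell}
\rho\bigl(y,\psi_j^{-1}(z)\bigr)\leq t_j^n(z)\,\ell_j.
\end{equation}
The point $z=\psi_j(y)$ satisfies \eqref{eq:cell}, and every $z$ satisfying it lies in $B(y,D_j)$. So $p_j^n$ is well defined and $\norm{p_j^n}\leq D_j$.

\begin{lemma}[Orthogonality lemma]\label{lem:orthogonal}
Let $x\notin Y'$ and $j\geq j_0(x)$. Then the set
\[
I_j=\{n\geq j:\pi_j^n\text{ is not constant on }B(x,4D_{j-1})\}
\]
has at most $k_j$ elements.
\end{lemma}

\begin{proof}
Fix $n^*$. We show $\abs{I_j\cap[1,n^*]}\leq k_j$ for $j\geq j_0(x)$ by downward induction on $j$. For $j>n^*$ the set is empty. Assume the bound for $j+1$, and let $n\in I_j$ with $n\leq n^*$.

Since $\pi_j^n=\pi_{j+1}^n\circ p_j^n$, the map $p_j^n$ is not constant on $B(x,4D_{j-1})$. So there is $z=z_n$ such that \eqref{eq:cell} holds at some point of this ball and fails at another. Therefore
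\begin{equation}\label{eq:face}
\bigl\lvert\rho(x,\psi_j^{-1}(z))-t_j^n(z)\ell_j\bigr\rvert\leq4D_{j-1}<\ell_j/2.
\end{equation}
In particular $z\in\psi_j(B(x,R_j))$ and $\rho(x,z)\leq D_j$. This gives
\[
p_j^n\bigl(B(x,4D_{j-1})\bigr)\subseteq B(x,2D_j)\subseteq B(z,3D_j)\subseteq B(x,4D_j).
\]
The first two inclusions show that $n\in T_j^{n^*}(z)$. The last shows that $T_j^{n^*}(z)\subseteq\{j\}\cup I_{j+1}$, so $\abs{T_j^{n^*}(z)}\leq1+k_{j+1}=b_j$ by induction. Hence $t_j^n(z)$ is the position of $n$ in the increasing enumeration of $T_j^{n^*}(z)$. By \eqref{eq:face}, this position is determined by $x$ and $z$. Thus $n\mapsto z_n$ is an injection into $\psi_j(B(x,R_j))$, and \eqref{eq:eventual} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
On $Y\setminus Y'$ define
\[
x\,F_m\,y\quad\Longleftrightarrow\quad\pi_1^n(x)=\pi_1^n(y)\text{ for all }n\geq m.
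\]
The $F_m$ are increasing finite Borel subequivalence relations of $E_\rho$. Let $x\notin Y'$ and $\rho(x,y)<\infty$, and choose $j\geq\max\{2,j_0(x)\}$ with $\rho(x,y)\leq D_{j-1}$. For every $n\geq j$, the map $p_{j-1}^n\circ\cdots\circ p_1^n$ sends $x$ and $y$ into $B(x,3D_{j-1})$. So $\pi_1^n(x)=\pi_1^n(y)$ unless $n\in I_j$. By Lemma~\ref{lem:orthogonal}, $x\,F_m\,y$ for some $m$. Hence $E_\rho$ is hyperfinite on $Y\setminus Y'$, and Lemma~\ref{lem:thin} covers $Y'$.
\end{proof}

\section{Partitions with sparse boundary}

In this section and the next, $(G,N)$ is moderate, with a fixed length function and a fixed $d$ as in \eqref{eq:moderate}, and $G$ acts in a Borel way on a standard Borel space $X$. We use the extended metrics
\[
\rho(x,y)=\min\{\abs g:gx=y\},
\qquad
\sigma_n(x,y)=\min\{r:y\in A_n^rx\}.
\]
Note that $\rho\leq n\sigma_n$. The word ``bounded'' refers to $\rho$. Put $\kappa(n)=100^{d(n)}$.

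\begin{lemma}\label{lem:net}
Let $n\geq1$ and $R\geq2$.
\begin{enumerate}[label=(\roman*)]
\item There are an integer $r$ with $R\leq r\leq10R^2$ and a Borel set $M\subseteq X$ such that $X=A_n^{2r}M$ and $\abs{M\cap A_n^{9r}x}\leq\kappa(n)$ for all $x$.
\item There is a Borel map $q:X\to X$ such that $q(x)\in A_n^{20R^2}x$ and $\abs{q(A_n^Rx)}\leq\kappa(n)$ for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A=A_n$, and let $a$ be least with $10^a\geq R$. The product of the ratios $\abs{A^{10r}}/\abs{A^r}$ over the $a$ values $r=10^a,\ldots,10^{2a-1}$ is at most $10^{2ad(n)}=\kappa(n)^a$. So one of these values has $\abs{A^{10r}}\leq\kappa(n)\abs{A^r}$, and it satisfies $R\leq r\leq10R^2$.

Let $M$ be a Borel maximal set whose points have pairwise $\sigma_n$-distance greater than $2r$. Then $X=A^{2r}M$. If $g_i\in A^{9r}$ and the $g_ix$ are distinct points of $M$, then the sets $A^rg_i$ are disjoint subsets of $A^{10r}$. This proves (i). For (ii), let $q(x)$ be the least point of $M\cap A^{2r}x$.
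\end{proof}

Let $\Gamma(n,R)$ be the Borel graph on $X$ in which distinct $x,y$ are adjacent when $y\in A_n^RB_nA_n^Rx$. A coloring of $X$ is \emph{good} for $\Gamma(n,R)$ if every monochromatic connected set is finite and lies in a single $N$-orbit. A good coloring need not be proper. This relaxation is what allows the next bound to hold for non-free actions.

\begin{proposition}\label{prop:coloring}
There is an elementary function $\beta$ such that for all $n\geq1$ and $R\geq1$, the graph $\Gamma(n,R)$ has a good Borel coloring $X\to\{0,1\}^{\beta(n)}$.
\end{proposition}

\begin{proof}
Let $b(n,R)$ be the least $b\geq1$ for which there is a good Borel coloring $X\to\{0,1\}^b$. Proper colorings are good, so
\begin{equation}\label{eq:crude}
b(n,R)\leq d(n)(R+1)^{2d(n)}.
\end{equation}
Put $m(n)=d(n)\kappa(3n)$. We claim that
\begin{equation}\label{eq:recursion}
b(n,R)\leq m(n)\bigl(2+\log b(3n,81R^2)\bigr).
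\end{equation}

Let $q$ be given by Lemma~\ref{lem:net}(ii) for $3n$ and $2R$. By \eqref{eq:normal}, the $\Gamma(n,R)$-neighbors of $x$ lie in $A_{3n}^{2R}B_nx$, so $q$ takes at most $m=m(n)$ values on them. Since $q(x)\in A_{3n}^{80R^2}x$, the map $q$ sends adjacent points of $\Gamma(n,R)$ to equal or adjacent points of $\Gamma(3n,81R^2)$. Let $c'$ be a good Borel coloring of the latter graph with $b'=b(3n,81R^2)$ bits, and put $w=c'\circ q$.

For each $x$, take the lexicographically least tuple $(i_1,\ldots,i_m)\in\{1,\ldots,b'\}^m$ with the following property: whenever $y$ is a neighbor of $x$ with $w(y)\neq w(x)$, the two strings differ at one of these positions. Let $c(x)$ consist of this tuple and the bits of $w(x)$ at these positions. It can be written with $m(1+\lceil\log b'\rceil)$ bits. If $x,y$ are adjacent and $c(x)=c(y)$, then $w(x)=w(y)$. So $q$ maps each $c$-monochromatic connected set onto a $c'$-monochromatic connected set. Since $q$ is finite-to-one and preserves each $N$-orbit, $c$ is good. This proves \eqref{eq:recursion}.

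Choose $h\geq1$ with $m(n)\leq\exp_h(n)$ for all $n$, and let $\beta(n)=\exp_{h+1}(n+4)$. Put $v=\log\beta(3n)=\exp_h(3n+4)$. Since $\exp_h(t)^3\leq\exp_h(3t)$ for $t\geq1$, and $9n+12\leq2^{n+4}$, we have
\begin{equation}\label{eq:beta}
2m(n)(2+v)\leq v^3\leq\exp_h(9n+12)\leq\beta(n).
\end{equation}

Suppose that $b(n_0,R_0)>\beta(n_0)$. Put $n_{i+1}=3n_i$, $R_{i+1}=81R_i^2$ and $u_i=b(n_i,R_i)/\beta(n_i)$. By \eqref{eq:recursion} and \eqref{eq:beta},
\[
u_i\leq\frac12+\frac{m(n_i)}{\beta(n_i)}\log u_{i+1},
\qquad
\frac{m(n_i)}{\beta(n_i)}\leq\frac12.
\]
So $u_i>1$ implies $\log u_{i+1}\geq2u_i-1\geq u_i$. Since $u_0>1$, we get $u_i\geq\exp_i(1)$ for all $i$. But $R_i\leq(81R_0)^{2^i}$, so by \eqref{eq:crude} the sequence $u_i$ is bounded by an elementary function of $i$. This is a contradiction.
\end{proof}

We next cut the $A_n$-graph into bounded pieces, so that a large ball of $G$ sees the cuts in only a few places. We first do this near a finite set.

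\begin{lemma}\label{lem:finite}
For all $n,L,R\geq1$ there is $D\geq1$ with the following property. For every finite $Z\subseteq X$ there is a map $p:A_n^RB_LZ\to X$ with $p(y)\in A_n^Dy$ for all $y$, such that for each $x\in Z$ the set
\[
\{z\in B_Lx:p\text{ is not constant on }A_n^Rz\}
\]
is covered by at most $d(n)$ many $\sigma_n$-balls of radius $D$.
\end{lemma}

\begin{proof}
Write $A,\sigma,d,\kappa$ for $A_n,\sigma_n,d(n),\kappa(n)$. Lemma~\ref{lem:net}(i) provides arbitrarily large $r$, so we can fix $r\geq R$ and $M$ as there with
\begin{equation}\label{eq:lll}
3\Bigl(\frac{\kappa(2R+1)}{r}\Bigr)^{d+1}(d+1)(8r)^d\abs{B_{2L}}^d\leq1.
\end{equation}
Put $D=8r$. This does not depend on $Z$.

For $u\in M$, choose $t_u\in\{2r+1,\ldots,3r\}$ independently and uniformly at random; only finitely many of these variables will matter. Let $p(y)$ be the least $u\in M$ with $\sigma(y,u)\leq t_u$. If $p$ is not constant on $A^Rz$, then for some $u$ this inequality holds at one point of $A^Rz$ and fails at another. In that case the event
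\[
V_z:\qquad \abs{\sigma(z,u)-t_u}\leq R\ \text{ for some }u\in M\cap A^{4r}z
\]
occurs. It has probability at most $\kappa(2R+1)/r$, and it depends only on the $t_u$ with $u\in A^{4r}z$.

Call $I\subseteq B_LZ$ \emph{spread} if it has $d+1$ points, its $\rho$-diameter is at most $2L$, and its points have pairwise $\sigma$-distance greater than $8r$. For spread $I$, the events $V_z$ with $z\in I$ are independent. So $V_I=\bigcap_{z\in I}V_z$ has probability at most $(\kappa(2R+1)/r)^{d+1}$. The event $V_I$ is mutually independent of all the $V_{I'}$ for which $I'$ misses $A^{8r}I$. The set $A^{8r}I$ has at most $(d+1)(8r)^d$ points, and each point lies in at most $\abs{B_{2L}}^d$ spread sets. By \eqref{eq:lll} and the Local Lemma, there is an outcome in which no $V_I$ occurs.

For this outcome, take a maximal subset of the set in the statement whose points have pairwise $\sigma$-distance greater than $8r$. It has at most $d$ points, and the balls of radius $D$ about them give the cover.
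\end{proof}

\begin{proposition}[Sparse boundary]\label{prop:sparse}
For all $n,K\geq1$ there are $D\geq1$, a Borel map $p:X\to X$ with $p(x)\in A_n^Dx$ for all $x$, and a bounded Borel map $\psi:X\to X$, such that each $x\in X$ satisfies at least one of the following:
\begin{enumerate}[label=(\roman*)]
\item $p$ is constant on $A_nz$ for every $z\in B_Kx$;
\item $\abs{\psi(B_Kx)}\leq d(n)\kappa(n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $A=A_n$, and put $L=3K$, $n'=n+2L$ and $\lambda=2^{\beta(n')}$. Let $R_1=1$. For $1\leq i\leq\lambda$, let $D_i$ be given by Lemma~\ref{lem:finite} for $n,L,R_i$, and let $R_{i+1}=R_i+D_i$. Put $D=R_{\lambda+1}$. By Proposition~\ref{prop:coloring}, the graph $\Gamma(n',2D)$ has a good Borel coloring with colors $1,\ldots,\lambda$. Here we use that the number of colors does not depend on the radius, since $D$ was defined from $\lambda$.

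Fix a color $i$. If $A^{R_i}B_Lx$ meets $A^{R_i}B_Ly$, then by \eqref{eq:normal}
\[
y\in B_LA^{2D}B_Lx\subseteq A_{n'}^{2D}B_{n'}x,
\]
so $x$ and $y$ are equal or adjacent. Hence, as $Z$ ranges over the components of the $i$th color class, the sets $A^{R_i}B_LZ$ are finite and pairwise disjoint. On each of them choose, in a Borel way, one of the finitely many maps satisfying Lemma~\ref{lem:finite} with constant $D_i$. Extend by the identity to get a Borel map $p_i:X\to X$. Put
\[
p=p_\lambda\circ\cdots\circ p_1,
\qquad
W=\{z\in X:p\text{ is not constant on }Az\}.
\]
Then $p(x)\in A^Dx$. The map $p_{i-1}\circ\cdots\circ p_1$ sends $Az$ into $A^{R_i}z$. So if $z\in W$, then for every $i$ the map $p_i$ is not constant on $A^{R_i}z$. Taking $i$ to be the color of $x$, we see that for every $x\in X$ the set $W\cap B_Lx$ is covered by at most $d(n)$ many $\sigma_n$-balls of radius $D$.

Let $q$ be given by Lemma~\ref{lem:net}(ii) for $n$ and $D$. Then $\abs{q(W\cap B_Lx)}\leq d(n)\kappa(n)$ for all $x$. Let $w(y)$ be the least point of $W\cap B_{2K}y$ if there is one, and $w(y)=y$ otherwise. Put $\psi=q\circ w$. If (i) fails at $x$, then $W$ meets $B_Kx$. In that case $w(B_Kx)\subseteq W\cap B_Lx$, which gives (ii).
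\end{proof}

\section{Proof of Theorem \ref{thm:main} and an upgrade}

\begin{theorem}\label{thm:upgrade}
If $(G,N)$ is moderate and $G/N$ is virtually polycyclic, then every Borel action of $G$ on a standard Borel space is hyperfinite.
\end{theorem}

We first turn Theorem~\ref{thm:dad} into a local rule that tolerates an elementary number of labels. For a labeling $v$ of a subset of a group and a group element $s$, write $v^s(h)=v(hs)$.

\begin{lemma}[Local rule lemma]\label{lem:rule}
Let $P$ be virtually polycyclic, let $S$ be a finite symmetric generating set containing $1$, and let $\gamma$ be elementary. Then there are $T\geq2$ and a function $\Theta$ from the injective maps $S^{T-1}\to\{0,1\}^{\gamma(T)}$ to $S^{T-1}$, such that for every injective $v:S^T\to\{0,1\}^{\gamma(T)}$,
\[
\bigl\lvert\{\Theta(v^s\upharpoonright S^{T-1})\,s:s\in S\}\bigr\rvert\leq C_P.
\]
\end{lemma}

\begin{proof}
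For $u\in P\setminus\{1\}$, call a labeling $v$ of $P$ \emph{$u$-proper} if $v(uh)\neq v(h)$ for all $h$. Let $\Omega$ be the space of families $\omega=(\omega_u)_{u\neq1}$ in which each $\omega_u:P\to\{0,1\}^3$ is $u$-proper. It is a product of nonempty compact zero-dimensional spaces. The action $(s\omega)_u=(\omega_u)^s$ is continuous. It is free, since $u\omega=\omega$ would give $\omega_u(u)=\omega_u(1)$.

Apply Theorem~\ref{thm:dad} to $S^2$ to get $\chi$. For $\omega\in\Omega$, join $h,h'\in P$ when $h'\in S^2h$ and $\chi(h\omega)=\chi(h'\omega)$, and let $K_\omega(h)$ be the component of $h$. Then
\begin{equation}\label{eq:components}
K_{s\omega}(1)\,s=K_\omega(s),
\qquad
\abs{\{K_\omega(s):s\in S\}}\leq C_P,
\end{equation}
where the second statement holds because elements of $S$ with the same color are joined. All the sets $K_\omega(1)$ lie in one finite set, so $\omega\mapsto K_\omega(1)$ is locally constant. By compactness there is $m\geq1$ such that $K_\omega(1)$ is contained in $S^m$ and is determined by the values $\omega_u(h)$ with $u,h\in S^m$.

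Now we recall the Cole--Vishkin reduction. Given a $u$-proper $v:P\to\{0,1\}^b$, relabel $h$ by the first position at which $v(h)$ and $v(uh)$ differ, together with the bit of $v(h)$ at that position. The new labeling is $u$-proper and uses $1+\lceil\log b\rceil$ bits, and the operation commutes with $v\mapsto v^s$. Starting from $b\geq3$, we reach $3$ bits after $t=\log^*b+O(1)$ steps, where $\log^*$ is the iterated logarithm. The final label of $h$ depends only on $v(h),v(uh),\ldots,v(u^th)$.

Take $b=\max\{\gamma(T),T\}$, padding labels with zeros if necessary. Since $\gamma$ is elementary, $t=o(T)$. So we may fix $T\geq3$ with
\[
(t+1)m\leq T-1,\qquad 2^b>\abs{S^m}.
\]
Let $v$ be an injective labeling of $S^{T-1}$ or of $S^T$. Extend it greedily to a labeling of $P$ that is $u$-proper for all $u\in S^m\setminus\{1\}$. For these $u$ let $\omega_u$ be the result of the reduction, and choose the other coordinates of $\omega\in\Omega$ arbitrarily. The set $K_\omega(1)$ depends only on $v\upharpoonright S^{T-1}$. Define $\Theta(v\upharpoonright S^{T-1})$ to be its element with the lexicographically least $v$-label.

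Finally, let $v$ be injective on $S^T$, and let $\omega$ be obtained from it as above. For $s\in S$, the point $s\omega$ is one of the possible outcomes for $v^s\upharpoonright S^{T-1}$. By \eqref{eq:components}, $\Theta(v^s\upharpoonright S^{T-1})s$ is the element of $K_\omega(s)$ with the least $v$-label, and there are at most $C_P$ such elements.
\end{proof}

From now on $G/N$ is virtually polycyclic. Write $G_x$ for the stabilizer of $x$. For a finite symmetric set $U\subseteq G$, we define the \emph{core}
\[
Y_U=\{x\in X:U\subseteq G_x\text{ and }G_xN=\langle U\rangle N\}.
\]
The cores are Borel, and there are countably many of them. They cover $X$, because each $G_xN/N$ is finitely generated.

Fix $U$ and write $Y=Y_U$. Let $H=\langle U\rangle N$, let $G_0$ be the normalizer of $H$ in $G$, and put
\[
P=G_0/H.
\]
This group is virtually polycyclic. We write $\bar g$ for the image of $g\in G_0$ in $P$. The next lemma says that on the core, $P$ moves the $N$-orbits freely, and the relations of $P$ hold up to elements of $N$ of controlled length.

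\begin{lemma}[Core lemma]\label{lem:core}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $x\in Y$ and $gx\in Y$, then $g\in G_0$.
\item If $x\in Y$ and $g,g'\in G_0$ have $\bar g\neq\bar g'$, then $gx$ and $g'x$ lie in different $N$-orbits.
\item Let $S\subseteq G_0$ be finite and symmetric with $1\in S$. There is an elementary function $\nu\geq1$ such that $S^{2T}\subseteq B_{\nu(T)}$ and, for all $x\in Y$ and $g,g'\in S^T$,
\[
\bar g=\bar g'\quad\Longrightarrow\quad g'x\in A_{\nu(T)}\,gx.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we have $gHg^{-1}=gG_xg^{-1}N=G_{gx}N=H$. For (ii), if $g'x\in Ngx=gNx$, then $g^{-1}g'\in NG_x=H$.

For (iii), we first check that the distortion of $H/N$ in $G_0/N$ is elementary. Since $P$ is virtually polycyclic, these two groups are joined by a finite subnormal series of finitely generated groups with finite or infinite cyclic factors. A subgroup of finite index is undistorted. Suppose $Q_2/Q_1$ is infinite cyclic, generated by the image of $t$. Consider a word of length $T$ in $t$ and the generators of $Q_1$ that represents an element of $Q_1$. It is a product of at most $T$ conjugates $t^ist^{-i}$, where $\abs i\leq T$ and $s$ is a generator of $Q_1$ or the inverse of one. Each such conjugate has length in $Q_1$ at most exponential in $T$. Composing these bounds along the series gives an elementary bound.

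So there is an elementary $\delta$ such that every element of $S^{2T}\cap H$ has the form $aw$, where $a\in N$ and $w$ is a product of at most $\delta(T)$ elements of $U$. Write $g^{-1}g'=aw$ in this way. Since $x$ lies in the core, $wx=x$, and hence
\[
g'x=gax=(gag^{-1})\,gx,
\qquad
gag^{-1}=g'w^{-1}g^{-1}.
\]
If $c$ bounds the lengths of the elements of $S\cup U$, then $\nu(T)=1+c(2T+\delta(T))$ works.
\end{proof}

\begin{proposition}\label{prop:core}
The restriction of $\rho$ to $Y$ satisfies the hypothesis of Theorem~\ref{thm:criterion} with $C=C_P$.
\end{proposition}

\begin{proof}
It is enough to find bounded Borel maps $\varphi,\psi:Y\to X$ with the required bounds. Indeed, we can then compose them with the map sending a point at finite distance from $Y$ to its least nearest point in $Y$.

Fix $r$. Choose a finite symmetric set $S$ with $G_0\cap B_r\subseteq S\subseteq G_0$ whose image $\bar S$ generates $P$. Let $\nu$ be given by Lemma~\ref{lem:core}(iii), and let $\beta$ be given by Proposition~\ref{prop:coloring}. Apply Lemma~\ref{lem:rule} to $\bar S$ and $\gamma=\beta\circ\nu$ to get $T$ and $\Theta$. Put
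\[
n=\nu(T),\qquad k(r)=d(n)\kappa(n).
\]

Now let $R$ be given. Apply Proposition~\ref{prop:sparse} to $n$ and $K=\max\{R,n\}$ to get $D$, $p$ and $\psi$. Let $c:X\to\{0,1\}^{\beta(n)}$ be a good Borel coloring of $\Gamma(n,D)$. Although $D$ depends on $R$, the number of bits is still $\beta(n)=\gamma(T)$.

For each $h\in P$ fix a lift $\tilde h\in G_0$ of least $S$-length, so that $h\in\bar S^i$ implies $\tilde h\in S^i$. For $y\in Y$ and $h\in\bar S^T$ put
\[
V_y(h)=p(\tilde hy),\qquad v_y(h)=c(V_y(h)).
\]
Define
\[
\varphi(y)=V_y\bigl(\Theta(v_y\upharpoonright\bar S^{T-1})\bigr)
\]
if $v_y$ is injective on $\bar S^{T-1}$, and $\varphi(y)=y$ otherwise. This is a bounded Borel map.

Let $x\in Y$. If Proposition~\ref{prop:sparse}(ii) holds at $x$, then $\psi$ takes at most $k(r)$ values on $B_Rx$, as required. So assume that $p$ is constant on $A_nz$ for every $z\in B_Kx$. We show that $\varphi$ takes at most $C_P$ values on $Y\cap B_rx$.

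Since $S^T\subseteq B_K$, Lemma~\ref{lem:core}(iii) shows that $V_x$ does not depend on the choice of lifts:
\begin{equation}\label{eq:lift}
p(gx)=V_x(\bar g)\qquad\text{for all }g\in S^T.
\end{equation}
Next, $v_x$ is injective. Indeed, for distinct $h,h'\in\bar S^T$, the points $V_x(h)$ and $V_x(h')$ lie in different $N$-orbits by Lemma~\ref{lem:core}(ii). They are adjacent in $\Gamma(n,D)$ because $S^{2T}\subseteq B_n$. As $c$ is good, their colors differ.

Let $y\in Y\cap B_rx$. By Lemma~\ref{lem:core}(i), $y=sx$ for some $s\in S$. For $h\in\bar S^{T-1}$ we have $\tilde hs\in S^T$, so \eqref{eq:lift} gives
\[
V_y(h)=p(\tilde hsx)=V_x(h\bar s).
\]
Thus $v_y$ agrees with $(v_x)^{\bar s}$ on $\bar S^{T-1}$. In particular it is injective there, and
\[
\varphi(y)=V_x\Bigl(\Theta\bigl((v_x)^{\bar s}\upharpoonright\bar S^{T-1}\bigr)\,\bar s\Bigr).
\]
By Lemma~\ref{lem:rule}, the right side takes at most $C_P$ values as $s$ ranges over $S$.
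\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:upgrade} and~\ref{thm:main}]
The orbit equivalence relation is $E_\rho$. By Proposition~\ref{prop:core} and Theorem~\ref{thm:criterion}, it is hyperfinite on each core. Countably many cores cover $X$, so Proposition~\ref{prop:closure}(i) gives Theorem~\ref{thm:upgrade}. Theorem~\ref{thm:main} follows by Lemma~\ref{lem:nilpotent}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (i), apply Theorem~\ref{thm:main} with $N=[G,G]$.

For (ii), the group $G$ is virtually solvable by the Tits alternative \cite{Tits}. By the Lie--Kolchin--Mal'cev theorem \cite[Chapter 3]{Wehrfritz}, it has a normal subgroup $G_1$ of finite index that is triangularizable over the algebraic closure of the field. Then $N=[G_1,G_1]$ is nilpotent and normal in $G$, and $G/N$ is finitely generated and virtually abelian. So Theorem~\ref{thm:main} applies.

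For (iii), let $N=\bigoplus_QL$, and use the word length given by finite generating sets of $L$ and $Q$. Let $B_n^L$ and $B_n^Q$ be the balls in these two groups. An element of $A_n$ is supported in $B_n^Q$ and takes values in $B_n^L$, so
\[
\abs{A_n^r}\leq\abs{B_{nr}^L}^{\abs{B_n^Q}}.
\]
Since $L$ has polynomial growth, there is $a$ with $\abs{B_{nr}^L}\leq(nr)^a\leq r^{an}$ for all $n\geq1$ and $r\geq2$. Both $\abs{B_n^Q}$ and $\abs{B_n}$ are at most exponential in $n$. Hence $(L\wr Q,N)$ is moderate, and Theorem~\ref{thm:upgrade} applies.
\end{proof}

\end{document}
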